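\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Vbr}{V_{\mathrm{br}}}
\newcommand{\Fbr}{F_{\mathrm{br}}}
\newcommand{\pre}{\preccurlyeq}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title[Dehn functions of the braided Thompson's groups]{The braided Thompson's groups have polynomial Dehn functions in all dimensions}
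\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to logarithmic factors, the $k$-dimensional Dehn function of $\Vbr$ is at most $n^{2+2/k}$ and that of $\Fbr$ is at most $n^{4+4/k}$. This strengthens, and reproves, the theorem of Bux, Fluch, Marschler, Witzel and Zaremsky that these groups are of type $\F_\infty$. For Thompson's groups $F$, $T$ and $V$ the method gives the optimal exponent $1+1/k$. In particular the Dehn function of $V$ is quadratic up to a power of $\log n$.
\end{abstract}

\maketitle

\noindent
A group $G$ of type $\F_\infty$ acts freely on a contractible complex $Y$ with cocompact skeleta. Its \emph{$k$-dimensional Dehn function} $\delta^k_G(n)$ is the volume needed to fill the $k$-spheres of volume at most $n$ in $Y$, so $\delta^1_G$ is the usual Dehn function. Using integral cycles and chains with the $\ell^1$-norm instead gives the \emph{filling function} $\FV^{k+1}_G$. Write $u\lesssim v$ if $u(n)\le Cv(Cn+C)+Cn+C$ for some $C$. Up to the associated equivalence these functions do not depend on $Y$ \cite{AWP,Young11}, and $\delta^k_G\lesssim\FV_G^{k+1}$ for $k\ge2$ \cite{ABDY}. Polynomial growth of all of them is a strong form of being of type $\F_\infty$; see \cite{SW}.

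The braided Thompson's group $\Vbr$ is due to Brin and Dehornoy \cite{Brin,Dehornoy}, and its pure version $\Fbr$ to Brady, Burillo, Cleary and Stein \cite{BBCS}. Bux, Fluch, Marschler, Witzel and Zaremsky \cite{BFMWZ} proved that both are of type $\F_\infty$. We make their theorem quantitative.

\begin{maintheorem}
The groups $\Vbr$ and $\Fbr$ are of type $\F_\infty$, and for every $k\ge1$ there is a constant $c$ such that
\begin{align*}
n^{1+1/k}&\lesssim\delta^k_{\Vbr}(n)\lesssim n^{2+2/k}(\log n)^c,\\
n^{1+1/k}&\lesssim\delta^k_{\Fbr}(n)\lesssim n^{4+4/k}(\log n)^c.
\end{align*}
The same upper bounds hold for $\FV^{k+1}$.
\end{maintheorem}

The proof uses neither arc complexes nor Morse theory. We first fill a cycle by simplices of all sizes, few of which are large. We subdivide these into small simplices whose vertices are diagrams with many feet. We then merge the feet along balanced trees, which stretches distances only by a logarithmic factor. This writes any large cycle as a sum of much smaller ones, and both the finiteness properties and the upper bounds follow.

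Without braids, the same argument finds the exact exponent.

\begin{theorem*}[Theorem~\ref{thm:all}]
Let $G$ be one of Thompson's groups $F$, $T$, $V$. For every $k\ge1$ there is a constant $c$ such that
\[
n^{1+1/k}\lesssim\delta^k_G(n)\lesssim n^{1+1/k}(\log n)^c.
\]
\end{theorem*}

The Dehn functions of $F$ and $T$ are quadratic, by Guba \cite{Guba06} and Migliorini \cite{Migliorini}. The same is conjectured for $V$, where the best bound was Lorrain's $n^6$ \cite{Lorrain}, improving Guba's $n^{11}$ \cite{Guba00}. Zaremsky asked whether all the $\delta^k$ of $F$, $T$ and $V$ are Euclidean, that is, equivalent to $n^{1+1/k}$; see \cite{Weis}. The work closest to ours is that of Weis \cite{Weis}, who proved that they are polynomial by a randomized Morse theory argument. He treats actions with finite stabilizers, which excludes the braided groups. Dehn functions of groups acting with infinite stabilizers are studied in \cite{SW,LIW}. The theorem of \cite{BFMWZ} has been extended to many other braided groups, for example in \cite{Witzel,SkipperWu,Spahn}, but we know of no earlier polynomial bound on any Dehn function of $\Vbr$ or $\Fbr$.

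The statement one would most like is that $\delta^k$ is Euclidean for all five groups. We do not prove or disprove this. For $F$, $T$ and $V$ a logarithmic gap remains, and for $\Vbr$ and $\Fbr$ there is a gap in the exponent.

\medskip

Section~\ref{sec:states} sets up a metric space of diagrams, and Section~\ref{sec:cycles} contains two lemmas on cycles in metric spaces. The subdivision is built in Section~\ref{sec:subdiv} and adapted to $\Fbr$ in Section~\ref{sec:pure}. In Section~\ref{sec:back} we pass from diagrams back to the group, and in Section~\ref{sec:proof} we prove the Main Theorem.

\section{Spraiges and states}\label{sec:states}

Throughout, $G$ is one of the five groups, and we put
\[
a=2\ \text{ for }\Vbr,\qquad a=4\ \text{ for }\Fbr,\qquad a=1\ \text{ for }F,T,V.
\]
Constants may depend on the dimension and on explicitly fixed parameters, but never on a number of strands. The letter $C$ may change its value from line to line.

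\subsection{The groupoid}

We use the language of \cite[Section~1]{BFMWZ}. A \emph{diagram} $(E_-,b,E_+)$ consists of two ordered binary forests with $N$ leaves each, and a braid $b\in B_N$ running from the leaves of $E_-$ down to those of $E_+$. An \emph{expansion} doubles a strand and adds a caret at each of its ends. A \emph{spraige} is a class of diagrams under expansion. Its \emph{heads} and \emph{feet} are the roots of $E_-$ and of $E_+$. Spraiges form a groupoid under stacking, in which we write $(E_-,b,E_+)=E_-bE_+^{-1}$. Each spraige has a unique reduced diagram, from which all its other diagrams arise by expansions. An iterated expansion replaces $b$ by a \emph{cabling}, in which each strand has become a bundle of parallel strands.

The spraiges with one head and one foot form $\Vbr$. Allowing only pure braids gives $\Fbr$. Replacing $B_N$ by $S_N$, by its subgroup of rotations, or by the trivial group gives $V$, $T$ or $F$. In these three cases ``braid'' means permutation.

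\subsection{Frames}

A \emph{state} is a spraige with one head in the groupoid belonging to $G$. Let $\St\supset G$ be the set of states, and $f(y)$ the number of feet of $y$. Write $y\le x$ if
\[
y=x\,b\,E^{-1}
\]
for a braid $b$ and a forest $E$. This is a preorder. We call $x$ a \emph{frame} for $y$, and $b$ and $E$ the \emph{coordinates} of $y$. They are unique, because the diagram $(1,b,E)$ is reduced. We \emph{label} each leaf of $E$ by the foot of $x$ at which its strand begins. Passing to a larger frame cables $b$ and multiplies it on the left by a braid independent of $y$. If $y'=xb'E'^{-1}$ is a second state, then
\begin{equation}\label{eq:quot}
y^{-1}y'=(E,\,b^{-1}b',\,E'),
\end{equation}
and the strands of this diagram join leaves with equal labels.

Let $\kappa(\varsigma)$ be the total number of carets in the reduced diagram of a spraige $\varsigma$. The following is \cite[Proposition~2.1]{BFMWZ} with a count added.

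\begin{lemma}\label{lem:sup}
A finite non-empty set $\tau$ of states has a least upper bound $x_\tau$, unique up to right multiplication by a braid. For $y_0\in\tau$ we have
$f(x_\tau)\le f(y_0)+\sum_{y\in\tau}\kappa(y_0^{-1}y)$.
\end{lemma}

\begin{proof}
Up to a braid, the upper bounds of $y_0$ are the states $y_0E$. We have $y\le y_0E$ if and only if $y_0^{-1}y$ has a diagram with top forest $E$. This happens if and only if $E$ contains the top forest of the reduced diagram. Take $E$ to be the union of these forests over $y\in\tau$.
\end{proof}

Put $N(\tau)=f(x_\tau)$. If all states in $\tau'$ are $\le x_\tau$, then $N(\tau')\le N(\tau)$. We may choose $x_\tau$ so that a given $y\in\tau$ has braid coordinate $1$.

\subsection{A metric on states}

A \emph{block crossing} is a cabling of an Artin generator $\sigma_i^{\pm1}$; it exchanges two adjacent intervals of strands. The \emph{block length} $|b|$ is the word length of $b$ with respect to all block crossings. It is always measured in the full group $B_N$ or $S_N$.

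\begin{lemma}\label{lem:block}
Deleting strands does not increase block length, and cabling preserves it. Every braid $b$ is a cabling of a braid with at most $3|b|+1$ strands.
\end{lemma}

\begin{proof}
Both operations take block crossings to block crossings or to the identity, and a cabling is undone by deleting strands. A block crossing separates at most three pairs of adjacent strands. Pairs that are never separated run parallel.
\end{proof}

Hence a spraige has a well defined block length, and we put
\[
d(y,y')=\kappa(y^{-1}y')+|y^{-1}y'|.
\]
This is a $G$-invariant metric on $\St$. To see the triangle inequality, multiply $(E_1,b,E_2)$ and $(E_3,b',E_4)$ by expanding the middle forests to $E_2\cup E_3$. The new top forest has no more carets than $E_1$ and $E_3$ together, the new bottom forest has no more than $E_2$ and $E_4$ together, and the new braid is a product of cablings of $b$ and $b'$. In a frame with $N$ feet, \eqref{eq:quot} gives
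\begin{equation}\label{eq:dist}
|b^{-1}b'|\le d(y,y')\le |b^{-1}b'|+2N.
\end{equation}

\begin{lemma}[Removing carets]\label{lem:forest}
Let $x$ have $N$ feet. There are $1$-Lipschitz self-maps $H_0=\id,H_1,\dots,H_M$ of $\{y\mid y\le x\}$ that preserve braid coordinates and satisfy $H_M(xbE^{-1})=xb$. For each $y$ the sequence $H_t(y)$ moves fewer than $N$ times, each time by distance $1$.
\end{lemma}

\begin{proof}
List the subsets of $\{1,\dots,N\}$ as $S_1,\dots,S_M$ in order of non-increasing size. To each caret of $E$ associate the set of labels of the leaves descending from it. Let $H_t$ remove the carets whose set is among $S_1,\dots,S_t$. A caret is removed only after its ancestors, so each move removes a single root caret.

The carets that cancel when \eqref{eq:quot} is reduced come in pairs with equal label sets. The two members of a pair are removed at the same time, and the surviving pairs still cancel. So $H_t$ increases neither summand of $d(y,y')$.
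\end{proof}

\section{Cycles in metric spaces}\label{sec:cycles}

\subsection{Chains and combings}

For a metric space $X$, let $C_*(X)$ be the oriented integral chain complex of the full simplex on the set $X$. A tuple with a repeated vertex is zero, and $0$-cycles have coefficient sum zero. We write $\|z\|$ for the $\ell^1$-norm. The \emph{mesh} of a chain is the largest diameter of its simplices.

\begin{convention}[Loops]\label{conv}
To control $\delta^1$, every statement about chains of dimension at most $2$ is also to be read in the following way. A $1$-chain is an edge path in the complete graph on $X$, and its norm is its length. A $2$-chain bounding an edge loop is an expression of the loop, up to backtracking, as a product of conjugates of boundaries of triangles. Its norm and mesh are the number and the largest diameter of these triangles. The proofs are the same in both readings. Indeed, we only build chains from cones and prisms, by applying maps of vertices, and by substituting paths for edges and fillings for triangles.
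\end{convention}

Let $z$ be a $j$-cycle with vertex set $Z$, and fix a total order on $Z$. For maps $H,H'\colon Z\to X$, the \emph{prism} over $z$ is obtained by replacing each simplex $[y_0,\dots,y_j]$, written in this order, by
\begin{equation}\label{eq:prism}
\sum_{i=0}^j(-1)^i[Hy_0,\dots,Hy_i,H'y_i,\dots,H'y_j].
\end{equation}
Its boundary is $H'z-Hz$. A \emph{combing} of $Z$ is a sequence of maps $H_0,\dots,H_M\colon Z\to X$ that starts with the inclusion and ends with a constant map. It has \emph{length at most $\ell$} if for each $y$ there are at most $\ell$ indices $t$ with $H_ty\ne H_{t+1}y$.

\begin{lemma}[Coning]\label{lem:cone}
Given a combing of length at most $\ell$, the cycle $z$ bounds a chain of norm at most $(j+1)\ell\|z\|$. Its simplices are terms of \eqref{eq:prism} with $(H,H')=(H_t,H_{t+1})$.
\end{lemma}

\begin{proof}
Take the negative of the sum of the prisms. The $i^{\text{th}}$ term of \eqref{eq:prism} vanishes unless $y_i$ moves.
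\end{proof}

\subsection{Filling one scale at a time}

The next lemma is a discrete version, with logarithmic losses, of Gromov's filling inequality \cite{Gromov}. It follows the multiscale scheme used by Young \cite{Young13}. The random maps and the estimate \eqref{eq:shift} come from the exponential shift method of Miller, Peng, Vladu and Xu \cite{MPX,MPVX}.

\begin{lemma}\label{lem:scales}
Fix $k,R\ge1$. Let $z$ be a $k$-cycle in a metric space, of mesh at most $R$ and norm at most $n$, where $n\ge2$. Then $z=\partial(c_1+\dots+c_M)$, where $2^M\le Cn^{1/k}$ and $c_m$ has mesh at most $C2^m\log n$ and norm at most $C2^{-mk}n\log n$.
\end{lemma}

\begin{proof}
Let $Z$ be the vertex set of $z$, and let $M$ be least with $n(2R/2^M)^k\le1/4$. For $1\le m\le M$ and $u\in Z$ take independent exponential random variables $\xi_{m,u}$ of mean $2^m$. Let $H_m(v)$ be the point $u\in Z$ maximizing $\xi_{m,u}-d(u,v)$. Comparing with $u=v$ shows that $d(v,H_mv)\le\max_u\xi_{m,u}$. We claim that for $\sigma\subseteq Z$ of diameter at most $R$,
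\begin{equation}\label{eq:shift}
\Pr\bigl(H_m(\sigma)\text{ has more than $i$ points}\bigr)\le(2R/2^m)^i.
\end{equation}
Fix $v\in\sigma$. For each $u\in H_m(\sigma)$, the value $\xi_{m,u}-d(u,v)$ is within $2R$ of the largest such value. Condition on which $i$ points have the largest values, and on all the other values, the largest of which we call $\lambda$. The $i$ largest values are then independent. Since the exponential distribution is memoryless, each is at most $\lambda+2R$ with probability at most $2R/2^m$. This proves \eqref{eq:shift}.

Put $H_0=\id$, and let $-c_m$ be the prism between $H_{m-1}$ and $H_m$. By independence and \eqref{eq:shift}, each term of \eqref{eq:prism} is non-zero with probability at most $(4R/2^m)^k$. For $m=1$ this bound is trivial. Hence each of the following events has probability at least $3/4$:
\begin{itemize}
\item $\|c_m\|\le4M(k+1)n(4R/2^m)^k$ for all $m$;
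\item $\xi_{m,u}\le2^m\log(4M|Z|)$ for all $m$ and $u$;
\item $H_M$ is injective on no simplex of $z$, so that $H_Mz=0$.
\end{itemize}
Choose an outcome in all three, and note that $M\le C\log n$ and $|Z|\le(k+1)n$.
\end{proof}

\section{Subdividing simplices}\label{sec:subdiv}

The goal of this section and the next is the following theorem.

\begin{theorem}[Subdivision]\label{thm:subdiv}
There are constants $C_j$ and a chain map $\phi\colon C_*(G)\to C_*(\St)$, equal to the identity on vertices, such that for every $j$-simplex $\sigma$ of diameter $r\ge1$:
\begin{enumerate}
\item $\phi(\sigma)$ has norm at most $C_jr^{aj}$ and mesh at most $C_j$;
\item each vertex of $\phi(\sigma)$ has at most $C_jr$ feet and lies within distance $C_jr^2$ of $\sigma$.
\end{enumerate}
\end{theorem}

We obtain $\phi$ as a composite of up to three chain maps. Each is built by induction on dimension: we define it on a simplex by applying Lemma~\ref{lem:cone} to the image of the boundary. It is important to work in the least upper bound of the simplex at hand, because by Lemma~\ref{lem:sup}
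\begin{equation}\label{eq:feet}
N(\sigma)\le1+jr.
\end{equation}

\subsection{Garside simplices}

In this subsection $G=\Vbr$. Write $b\pre b'$ if $b^{-1}b'$ is a positive braid, and let $\Delta$ be the half twist. We use these standard facts \cite{EM}, \cite[Chapter~9]{Epstein}.
\begin{itemize}
\item The order $\pre$ is a lattice order on $B_N$. It is invariant under left multiplication, and under right multiplication by $\Delta$.
\item The \emph{simple} braids, those with $1\pre s\pre\Delta$, are the positive braids in which any two strands cross at most once. Each permutation comes from exactly one of them. For simple braids, $s\pre s'$ if and only if every pair of strands that crosses in $s$ also crosses in $s'$.
\item Let $|b|_\Delta$ be the word length with respect to simple braids. If $|b|_\Delta\le m$ then $\Delta^{-m}\pre b\pre\Delta^m$, and the latter condition implies $|b|_\Delta\le3m$.
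\end{itemize}
Cabling and deleting strands preserve positivity and simplicity. So there are a well defined preorder $y\pre y'$ and a pseudo-metric $d_\Delta(y,y')=|y^{-1}y'|_\Delta$ on states, which can be read off from the braid coordinates in any common frame. A block crossing or its inverse is simple, so $d_\Delta\le d$.

A \emph{Garside simplex} is a set of states that can be listed as $y_0\pre\dots\pre y_j$ with the braid of $y_0^{-1}y_j$ simple. These form a simplicial complex, modeled on Bestvina's normal form complex \cite{Bestvina,CMW}.

\begin{proposition}\label{prop:garside}
There is a chain map $\phi_1\colon C_*(\Vbr)\to C_*(\St)$, equal to the identity on vertices, with the following property. If $\sigma$ is a $j$-simplex of diameter $r\ge1$, then $\phi_1(\sigma)$ consists of Garside simplices and has norm at most $Cr^j$. Its vertices are $\le x_\sigma$ and lie within $d_\Delta$-distance $Cr$ of $\sigma$.
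\end{proposition}

\begin{proof}
Choose $x=x_\sigma$ so that some vertex of $\sigma$ has braid coordinate $1$. By induction the vertices of $z=\phi_1(\partial\sigma)$ are $\le x$, and their braid coordinates lie between $\Delta^{-m}$ and $\Delta^m$ for some $m\le Cr$. Comb them by sending $xbE^{-1}$ successively to
\[
xb=x(b\wedge\Delta^m),\quad x(b\wedge\Delta^{m-1}),\quad\dots,\quad x(b\wedge\Delta^{-m})=x\Delta^{-m}.
\]
Order the vertices of $z$ so that those with $\pre$-larger braid coordinate come first. The first step does not change braid coordinates, so its prism consists of Garside simplices. For a later step, consider a simplex of $z$ with largest coordinate $b$ and smallest coordinate $b'$. Each term of \eqref{eq:prism} is a $\pre$-decreasing sequence running from $b\wedge\Delta^p$ to $b'\wedge\Delta^{p-1}$, for some $p$. It is a Garside simplex because
\[
(b'\wedge\Delta^{p-1})\Delta=b'\Delta\wedge\Delta^p\succcurlyeq b\wedge\Delta^p.
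\]
The combing has length at most $2m+1$ and stays between $\Delta^{-m}$ and $\Delta^m$. Now apply Lemma~\ref{lem:cone}.
\end{proof}

\subsection{Sweeping}

For a braid $b$ on $N$ strands and $0\le t\le N$, define $\rho_t(b)$ by deleting the strands that begin at positions $1,\dots,t$ and adding $t$ straight strands on the left. By Lemma~\ref{lem:block},
\begin{equation}\label{eq:rho}
|\rho_t(b)^{-1}\rho_t(b')|\le|b^{-1}b'|.
\end{equation}
Suppose that $b$ is simple. The pairs crossing in $\rho_t(b)$ are those that cross in $b$ and involve none of the first $t$ strands. Hence $1\pre\rho_{t+1}(b)\pre\rho_t(b)\pre b$. Moreover, $\rho_t(b)$ is obtained from $\rho_{t+1}(b)$ by moving one strand to the right across an interval, which is at most one block crossing. The last statement also holds for every $b\in S_N$. In particular, simple braids and permutations have block length at most $N$.

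\begin{proposition}\label{prop:sweep}
Let $K$ be the complex of Garside simplices if $G=\Vbr$, and the full simplex on $G$ if $G\in\{F,T,V\}$. There is a chain map $\phi_2\colon C_*(K)\to C_*(\St)$, equal to the identity on vertices, with the following property. For a $j$-simplex $\tau$, the chain $\phi_2(\tau)$ has norm at most $CN(\tau)^j$ and mesh at most $j$, and its vertices are $\le x_\tau$. If $G=\Vbr$ and $\tau=\{y_0\pre\dots\pre y_j\}$, these vertices also satisfy $y_0\pre y\pre y_j$.
\end{proposition}

\begin{proof}
Let $x=x_\tau$ and $z=\phi_2(\partial\tau)$. For $\Vbr$, choose $x$ so that $y_0$ has braid coordinate $1$. By induction the vertices of $z$ then have simple braid coordinates, all of them $\pre$ the coordinate of $y_j$.

First apply the maps of Lemma~\ref{lem:forest}, which bring each vertex to the form $xb$. For $\Vbr$ and $V$, continue with $x\rho_1(b),\dots,x\rho_N(b)=x$. For $T$, pass from $xb$ to $x$ in one step, noting that a rotation is a single block crossing. For $F$ we have already reached $x$.

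This combing has length at most $2N(\tau)$ and steps of size at most $1$. Its maps are $1$-Lipschitz by \eqref{eq:dist} and \eqref{eq:rho}. So Lemma~\ref{lem:cone} multiplies the norm by at most $2jN(\tau)$ and raises the mesh by at most $1$. The last assertion follows from $1\pre\rho_t(b)\pre b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subdiv} for $G\ne\Fbr$]
For $F$, $T$ and $V$ take $\phi=\phi_2$, and use \eqref{eq:feet} and \eqref{eq:dist}. For $\Vbr$ take $\phi=\phi_2\phi_1$. Each simplex $\tau$ of $\phi_1(\sigma)$ has $N(\tau)\le N(\sigma)\le Cr$, which gives (1). Each vertex of $\phi(\sigma)$ is $\le x_\sigma$ and lies within $d_\Delta$-distance $Cr$ of $\sigma$. Simple braids have block length at most $N(\sigma)$, so \eqref{eq:dist} gives (2).
\end{proof}

\section{The pure case}\label{sec:pure}

For $\sigma\subset\Fbr$, the chain $\phi_2\phi_1(\sigma)$ usually has vertices that are not pure, so one more subdivision is needed. For $b\in B_N$, let $s_b$ be the simple braid with the same permutation as $b$, and put
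\[
P(b)=bs_b^{-1}\in PB_N.
\]
The map $P$ commutes with cabling and with left multiplication by pure braids.

\subsection{Synchronizing Artin's combing}

On $PB_N$ the maps $\rho_t$ are homomorphisms. Let $\Phi_t$ be the kernel of $\rho_t$ on $\rho_{t-1}(PB_N)$. By Artin's theorem \cite[Section~1.3]{KT} it is a free group. As a basis we take the braids
\[
e_{t,j}=\sigma_t\cdots\sigma_{j-1}\sigma_{j-1}\cdots\sigma_t\qquad(t<j\le N),
\]
in which strand $t$ encircles the strands $t+1,\dots,j$. Each has block length at most $2$.

For $q\in PB_N$ write $\rho_{t-1}(q)=\rho_t(q)w_t$, where $w_t$ is a reduced word in this basis. Erasing the letters of $w_1$ from the right, then those of $w_2$, and so on, gives the \emph{Artin path} from $q$ to $1$. Paths of this kind are known to fellow travel asynchronously \cite{Bridson}. We need them to do so synchronously, and uniformly in $N$.

\begin{lemma}\label{lem:sync}
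For every $L$ there is an $L'$ with the following property. Every finite set $Z\subset PB_N$ has a combing $(H_m)$ in which each point traverses its Artin path, with pauses, such that $|q^{-1}q'|\le L$ implies $|(H_mq)^{-1}H_mq'|\le L'$ for all $m$.
\end{lemma}

\begin{proof}
We treat one value of $t$ at a time, and write $\Phi=\Phi_t$. In this proof ``bounded'' and ``close'' refer to bounds that depend only on $L$.

First, an element of $\Phi$ of bounded block length has bounded word length in the $e_{t,j}$. Indeed, by Lemma~\ref{lem:block} it is a cabling of one of finitely many pure braids, and we may assume that strand $t$ forms a bundle by itself. The smaller braid lies in the corresponding free group, and the cabling takes basis elements to basis elements.

For $u\in\rho_t(PB_N)$, let $\Tr_u$ be the Cayley tree of $\Phi$ for the basis $ue_{t,j}u^{-1}$, rooted at $1$ and with metric $d_u$. Given $q$, put $u=\rho_t(q)$ and $\xi=\rho_{t-1}(q)u^{-1}\in\Phi$. The relevant part of the Artin path consists of the elements $\eta u$, where $\eta$ runs along the geodesic from $\xi$ to $1$ in $\Tr_u$.

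Fix a probability measure of full support on $\Phi$. For $\lambda\in[0,1]$, let $A_u(\lambda)$ be the subtree of those vertices of $\Tr_u$ whose set of descendants, including the vertex itself, has measure at least $\lambda$. At time $\lambda$ we send $q$ to $\eta u$, where $\eta$ is the nearest point projection of $\xi$ to $A_u(\lambda)$. The measure strictly decreases away from the root. So as $\lambda$ goes from $0$ to $1$, the point $\eta$ traverses the geodesic one edge at a time. Since $Z$ is finite, finitely many values of $\lambda$ suffice.

Now let $q'=qs$ with $|s|\le L$, and define $u'=u\rho_t(s)$ and $\xi'$ accordingly. The elements $\rho_{t-1}(s)\rho_t(s)^{-1}$ and $\rho_t(s)^{\pm1}e_{t,j}\rho_t(s)^{\mp1}$ of $\Phi$ have bounded block length, hence bounded word length. So there is a bounded integer $\Lambda$ such that $d_u(\xi,\xi')\le\Lambda$ and the metrics $d_u$ and $d_{u'}$ are $\Lambda$-bi-Lipschitz. Any path in a tree covers the geodesic between its ends, so
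\begin{equation}\label{eq:cancel}
[\zeta,\zeta']_u\ \text{ lies within $d_{u'}$-distance $\Lambda^2$ of }\ [\zeta,\zeta']_{u'}
\end{equation}
for all $\zeta,\zeta'\in\Phi$, where the brackets denote geodesics.

Fix $\lambda$, and write $A=A_u(\lambda)$ and $A'=A_{u'}(\lambda)$. For $\zeta\in A$, let $\zeta^*$ be the vertex $\Lambda^2$ steps from $\zeta$ towards the root in $\Tr_{u'}$, or the root if that is nearer. By \eqref{eq:cancel}, every descendant of $\zeta$ in $\Tr_u$ is a descendant of $\zeta^*$ in $\Tr_{u'}$. Hence $\zeta^*\in A'$. By symmetry, $A$ and $A'$ are at bounded Hausdorff distance.

Let $\eta$ be the projection of $\xi$ to $A$ in $\Tr_u$, and $\eta'$ the projection of $\xi$ to $A'$ in $\Tr_{u'}$. Choose $\zeta\in A$ close to $\eta'$. Since $\eta\in[\xi,\zeta]_u$, it follows from \eqref{eq:cancel} that $\eta$ is close to a point of $[\xi,\eta']_{u'}$. The distance from that point to $\eta'$ equals its distance to $A'$, which is bounded because $\eta\in A$. So $\eta$ is close to $\eta'$. Projections are $1$-Lipschitz, so $\eta$ is also close to the projection $\eta''$ of $\xi'$ to $A'$. Finally,
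\[
|(\eta u)^{-1}\eta''u'|\le2d_u(\eta,\eta'')+L.\qedhere
\]
\end{proof}

\subsection{Shears}

Artin paths can be exponentially long. We now single out a class of pure braids whose Artin paths are short and stay within the class.

Consider configurations $z=(z_1,\dots,z_N)$ of distinct points in $\mathbb C$. We read a braid from a path of configurations by projecting to the real axis, counting a crossing as positive if the lower point moves from left to right. Let $\U$ be the convex set $\{\operatorname{Im}z_1<\dots<\operatorname{Im}z_N\}$, with base point $z_l=l+il$. A path $\omega$ with both ends in $\U$ represents a pure braid $[\omega]$.

A configuration is \emph{generic} if its real parts are distinct and so are its imaginary parts. It has \emph{type $b$} if it lies in $\U$ and its real parts are ordered like the lower ends of the strands of $b$. The straight path from the base point to such a configuration reads $s_b$.

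\begin{definition}[Shears and tame braids]
A \emph{horizontal shear} is a path between generic configurations along which all imaginary parts are constant, subject to one condition. There must be at most two horizontal lines, missing the points, such that two points in the same complementary strip never have the same real part. A \emph{vertical shear} is defined by exchanging the axes.

A pure braid $q$ is \emph{$K$-tame for $b$} if $q=P(b)[\omega]$, where $\omega$ is a concatenation of at most $K$ shears that starts at a configuration of type $b$ and ends in $\U$.
\end{definition}

\begin{lemma}\label{lem:tame}
Let $q$ be $K$-tame for $b$.
\begin{enumerate}
\item This remains true if $q$ and $b$ are multiplied on the left by the same pure braid, or cabled with the same widths at the top.
\item For every $b'$, the braid $q$ is $(K+3|b^{-1}b'|)$-tame for $b'$.
\item If $P(b)=1$, then the Artin path of $q$ has length at most $5^KN^2$, and its vertices are $(5^K+K+5)$-tame for $b$.
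\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim is clear. For the second, replace each $z_l$ by a tiny diagonal cluster that is translated along with $z_l$. This takes shears to shears.

(2) We may assume that $b=b'\beta$ for a block crossing $\beta$. Suppose that $\omega$ starts at $z$. Take a configuration of type $b'$ with the same imaginary parts as $z$. One of the two blocks of $\beta$ occupies a vertical strip. Move it above or below all other points, according to the sign of $\beta$. Then move all real parts linearly to those of $z$, and return the block to its original heights. These three shears read $\beta$, so they represent $s_{b'}\beta s_b^{-1}=P(b')^{-1}P(b)$. Put them in front of $\omega$.

(3) Let $q=[\omega]$, where $\omega$ runs from $z$ to $z'$, and fix $t$. With two shears, park the points $1,\dots,t$ far to the left and then far below. Then let the other points follow $\omega$. This represents $\rho_t(q)$ by $K+2$ shears.

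To describe $w_t$, ignore the points with index less than $t$. A horizontal shear extends to an isotopy of the plane that has the form $(u,v)\mapsto(h(u),v)$ on each strip, interpolated in thin bands around the two lines. Up to homotopy in the complement of the points, it takes a path made of $m$ horizontal and vertical segments to one made of at most $5m$. The same holds for vertical shears. Transporting the vertical ray from $-i\infty$ to $z_t$ along $\omega$ therefore gives a path $\alpha$ from $-i\infty$ to $z'_t$ with at most $5^K$ such segments. We put $\alpha$ in general position.

Dragging the point $t$ along the moving ray homotopes $\omega$ to the following motion: the point $t$ goes far down, the others follow $\omega$, and then the point $t$ comes back along $\alpha$. So $w_t$ is the class of $\alpha$ in the fundamental group of $\mathbb C\setminus\{z'_{t+1},\dots,z'_N\}$, based in the half-plane below these points.

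Let $\Pi$ be the polygonal line through $z'_{t+1},\dots,z'_N$, continued by the vertical ray above $z'_N$. Its complement is simply connected, and its edge beginning at $z'_j$ is dual to $e_{t,j}$. So the crossings of $\alpha$ with $\Pi$ spell a word for $w_t$. Each segment of $\alpha$ crosses $\Pi$ at most $N$ times. Hence $w_t$ has length at most $5^KN$, and summing over $t$ gives the first claim.

Every prefix $v$ of the reduced word $w_t$ equals, in $\Phi_t$, a prefix of the word just spelled. A horizontal line meets $\Pi$ at most once. So $v$ is represented by an initial part of $\alpha$, followed by a horizontal segment leading far away from $\Pi$ and a vertical segment leading down. The parked point $t$ reaches the start of this path by one more horizontal segment, and the other parked points stay below it. Moving a single point along a segment is a shear. Thus $\rho_t(q)v$ is represented by at most $(K+2)+(5^K+3)$ shears.
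\end{proof}

\subsection{The subdivision for $\Fbr$}

Call a state $y$ of $\Vbr$ \emph{admissible} if $ys^{-1}$ is pure for some simple braid $s$, and put $P(y)=ys^{-1}$. Equivalently, $y$ is a pure state times a braid. If $y$ is admissible and $y\le y'$, then $y'$ is admissible. So a set $\tau$ of admissible states has a pure least upper bound $x_\tau$, and we use only pure frames from now on. If $y$ has braid coordinate $b$ in such a frame, then $P(y)$ has braid coordinate $P(b)$.

\begin{proposition}\label{prop:pure}
Fix $R$, and consider the simplices of diameter at most $R$ whose vertices are admissible states. There is a chain map $\phi_3$ from their chain complex to chains of pure states, equal to $P$ on vertices, with the following property. For a $j$-simplex $\tau$, the chain $\phi_3(\tau)$ has norm at most $CN(\tau)^{2j}$ and mesh at most $C$. Its vertices are $\le x_\tau$ and lie within distance $CN(\tau)^2$ of $\tau$.
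\end{proposition}

\begin{proof}
We add the following to the induction hypothesis: in the frame $x_\tau$, the braid coordinate of each vertex of $\phi_3(\tau)$ is $K_j$-tame for the coordinate of some vertex of $\tau$. For vertices this holds with $K_0=0$.

Let $b$ be the braid coordinate of a vertex of $\tau$, and choose the pure frame $x=x_\tau$ so that $P(b)=1$. By Lemma~\ref{lem:tame}(1) and (2), the vertices of $\phi_3(\partial\tau)$ have coordinates that are $(K_{j-1}+3R)$-tame for $b$. Comb them first by Lemma~\ref{lem:forest} and then by Lemma~\ref{lem:sync}. By Lemma~\ref{lem:tame}(3), this combing has length at most $CN(\tau)^2$, and all its vertices are $K_j$-tame for $b$, for a suitable $K_j$. Its steps have size at most $2$, and it keeps the vertices of each simplex a bounded distance apart. Now apply Lemma~\ref{lem:cone}. All vertices lie within $CN(\tau)^2$ of $x$, and $x$ lies within $2N(\tau)$ of $\tau$ because $b$ is simple.
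\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subdiv} for $\Fbr$]
The combings of Section~\ref{sec:subdiv} only ever replace a state $y$ by a state $y'\ge y$. So for $\sigma\subset\Fbr$ all vertices of $\phi_2\phi_1(\sigma)$ are admissible. In dimension $j$ this chain has mesh at most $j$. The construction of $\phi_3$ on a simplex does not depend on $R$; only the constants do. So we may put $\phi=\phi_3\phi_2\phi_1$. Every simplex $\tau$ of $\phi_2\phi_1(\sigma)$ has $N(\tau)\le N(\sigma)\le Cr$. Hence $\phi(\sigma)$ has norm at most $Cr^{2j}r^{2j}$, and the remaining claims follow from the case of $\Vbr$ and Proposition~\ref{prop:pure}.
\end{proof}

\section{From states to group elements}\label{sec:back}

We return to an arbitrary $G$. To turn a state into a group element we merge its feet along a tree. The trees we use are the randomized search trees of Seidel and Aragon \cite{SA}.

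\begin{lemma}[Balancing]\label{lem:balance}
Let $n\ge3$, and let $W$ be a set of at most $n$ states, each with at most $n$ feet. There is a map $W\to G$ that fixes $W\cap G$ and is $(C\log n)$-Lipschitz.
\end{lemma}

\begin{proof}
Choose a common frame $x$ for $W$, and give its feet independent uniform priorities in $[0,1]$. Let $y=xbE^{-1}\in W$. Each foot of $y$ is the root of a tree in $E$, and we label it by the label of the rightmost leaf of that tree. Each gap between consecutive feet of $y$ receives the priority of the label on its left. Let $U_y$ be the binary tree on the feet of $y$ obtained by splitting recursively at the gap of highest priority. We send $y$ to $yU_y^{-1}\in G$.

The depth of a leaf of $U_y$ is the number of record priorities seen when reading leftwards from it, plus the number seen when reading rightwards. Among $m$ independent priorities, the $i^{\text{th}}$ is a record with probability $1/i$, independently of the others. So the number $\nu$ of records satisfies $\mathbb E(2^\nu)=m+1\le n$, and $\nu$ exceeds $4\log_2n$ with probability at most $n^{-3}$. There are at most $2n^2$ such readings. Hence we can fix the priorities so that every $U_y$ has height at most $h=8\log_2n$.

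Let $d(y,y')=L\ge1$, and let $(E_-,b,E_+)$ be the reduced diagram of $y^{-1}y'$. Call a strand \emph{plain} if it begins and ends at trivial trees. A plain strand joins a foot of $y$ to a foot of $y'$. These feet have the same label, because \eqref{eq:quot} is an expansion of the reduced diagram. At most $2\kappa(y^{-1}y')$ strands are not plain. So by Lemma~\ref{lem:block} the plain strands fall into at most $4L$ runs of consecutive parallel strands. Mark the first and last foot of each run, and all feet that are not on plain strands. Each of $y$ and $y'$ has at most $9L$ marked feet.

A proper interval of feet spans a subtree of $U_y$ exactly when its bounding gaps have higher priority than all gaps inside it. A subtree without marked leaves lies inside a run, together with both of its bounding gaps. It is therefore also a subtree of $U_{y'}$, and conversely. All these subtrees cancel in
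\[
(yU_y^{-1})^{-1}\,y'U_{y'}^{-1}=U_yE_-\,b\,E_+^{-1}U_{y'}^{-1}.
\]
The remaining carets of $U_y$ and $U_{y'}$ are ancestors of marked leaves, so there are at most $18Lh$ of them. The block length is unchanged, so the images are at distance at most $L+18Lh$.
\end{proof}

\begin{proposition}[Coarse filling]\label{prop:coarse}
Fix $k,R\ge1$. Every $k$-cycle $z$ in $(G,d)$ of mesh at most $R$ and norm at most $n$, where $n\ge2$, bounds a chain in $G$ of mesh at most $C\log n$ and norm at most $Cn^{a(1+1/k)}(\log n)^C$.
\end{proposition}

\begin{proof}
Write $z=\partial c$ with $c=c_1+\dots+c_M$ as in Lemma~\ref{lem:scales}. By Theorem~\ref{thm:subdiv}, and since $a(k+1)>k$,
\[
\|\phi c\|\le\sum_{m=1}^MC2^{-mk}n\log n\,(2^m\log n)^{a(k+1)}\le Cn^{a(1+1/k)}(\log n)^C.
\]
Put $D=0$ on vertices. For a simplex $\sigma\subset G$ of diameter at most $R$, define $D\sigma$ inductively as the cone from a vertex of $\sigma$ over the cycle $\sigma-\phi\sigma-D\partial\sigma$. By Theorem~\ref{thm:subdiv}, the norm and mesh of $D\sigma$ are bounded, and so are the numbers of feet of its vertices. We get $z=\partial(\phi c+Dz)$.

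The chain $\phi c+Dz$ has bounded mesh and satisfies the required norm bound. It has polynomially many vertices, each with polynomially many feet. Apply the map of Lemma~\ref{lem:balance}, which fixes $z$.
\end{proof}

It remains to compare $d$ with a word metric. Sharper estimates for $\Vbr$ are in \cite{BC}.

\begin{lemma}\label{lem:word}
The group $G$ is finitely generated, and every $g\in G$ has word length at most $Cd(1,g)^4$.
\end{lemma}

\begin{proof}
We use that $F$ is finitely generated, and that an element of $F$ with $m$ leaves has word length at most $Cm$ \cite{Burillo}. Let $g=UbU'^{-1}$ be a reduced diagram with $m$ leaves, and let $L=d(1,g)\ge1$. Then $m,|b|\le L$.

If $G\neq\Fbr$, then $b$ is a product of at most $L$ block crossings, which for $T$ we take to be a single rotation. If $G=\Fbr$, let $1=b_0,\dots,b_\ell=b$ be the prefixes of a shortest word in block crossings. Then $b$ is the product of the braids $P(b_{i-1})^{-1}P(b_i)$. Each of these is $3$-tame for $s_{b_{i-1}}$, by Lemma~\ref{lem:tame}(1) and (2). So by part (3), $b$ is a product of at most $CLm^2$ braids $e_{t,j}^{\pm1}$.

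In all cases, $b$ is a product of at most $CL^3$ cablings $\gamma$ of braids from a fixed finite list, each having at most four strands. Insert $U^{-1}U$ between the factors. Each $U\gamma U^{-1}$ has the form $g_1g_0g_2$, where $g_0$ comes from a fixed finite subset of $G$ and $g_1,g_2\in F$ have at most $m$ leaves. Also $UU'^{-1}\in F$ has at most $m$ leaves.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

The Main Theorem is the braided case of the following.

\begin{theorem}\label{thm:all}
Each of the five groups $G$ is of type $\F_\infty$. For every $k\ge1$ there is a constant $c$ such that both $\delta^k_G$ and $\FV^{k+1}_G$ lie between $n^{1+1/k}$ and $n^{a(1+1/k)}(\log n)^c$ in the order $\lesssim$.
\end{theorem}

\begin{proof}
\emph{Upper bounds.} We construct free cocompact $G$-complexes $Y^1\subset Y^2\subset\cdots$, starting from a Cayley graph. The complex $Y^k$ will be $k$-dimensional and $(k-1)$-connected, and will satisfy the claimed filling inequalities for cycles of dimension $1,\dots,k-1$. Suppose that $Y^k$ is given, and put $\alpha=a(1+1/k)$. If $k=1$, we work with loops as in Convention~\ref{conv}.

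By induction on dimension we choose the following maps.
\begin{itemize}
\item An equivariant chain map $\iota\colon C_*(Y^k)\to C_*(G)$ that is the identity on vertices. Images of cells have bounded norm and mesh, by cocompactness.
\item A chain map $\psi\colon C_j(G)\to C_j(Y^k)$ for $j\le k$ that is the identity on vertices and satisfies $\|\psi\sigma\|\le C(1+\diam\sigma)^C$. Here we use Lemma~\ref{lem:word} for edges, and the filling inequalities already established for higher simplices.
\item A chain homotopy $h$ between $\id$ and $\psi\iota$, defined in degrees below $k$, that has bounded norm on cells. This uses the same inequalities.
\end{itemize}
For each $k$-cell $e$, the chain $e-\psi\iota e-h\partial e$ is a cycle of bounded norm. Let $z$ be a $k$-cycle in $Y^k$ of norm at most $n$. Then $z-\psi\iota z$ is a sum of at most $n$ cycles of bounded norm. Write $\iota z=\partial c'$ as in Proposition~\ref{prop:coarse}. Then $\psi\iota z$ is the sum of the cycles $\psi\partial\sigma$ over the simplices $\sigma$ of $c'$. Altogether:
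\begin{equation}\label{eq:decomp}
\begin{gathered}
z\text{ is a sum of at most }Cn^\alpha(\log n)^C\text{ cycles,}\\
\text{each of norm at most }C(\log n)^C.
\end{gathered}
\end{equation}

Choose $n_0\ge2$ so that for $n>n_0$ these two bounds are at most $n^{\alpha+1}$ and $n^{1/2}$. A cycle of norm at most $n_0$ is a sum of at most $n_0$ connected cycles of norm at most $n_0$, and there are finitely many orbits of these. Form $Y^{k+1}$ by attaching a free orbit of $(k+1)$-cells for each of them. For $k\ge2$ this is possible by the Hurewicz theorem.

Let $u(n)$ be the volume needed in $Y^{k+1}$ to fill the $k$-cycles of norm at most $n$. Then $u(n_0)<\infty$, and by \eqref{eq:decomp} we have $u(n)\le n^{\alpha+1}u(n^{1/2})$ for $n>n_0$. By induction, $u(n)\le u(n_0)n^{2\alpha+2}$. In particular $Y^{k+1}$ is $k$-connected. Applying \eqref{eq:decomp} once more gives
\[
u(n)\le Cn^\alpha(\log n)^C\,u\bigl(C(\log n)^C\bigr)\le C'n^\alpha(\log n)^c.
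\]
For $k=1$ this bounds $\delta_G^1$. It also bounds $\FV^2_G$, because a $1$-cycle is a sum of loops whose lengths add up to its norm. For $k\ge2$ it bounds $\FV^{k+1}_G$, and hence $\delta^k_G$. The union $Y=\bigcup_kY^k$ is contractible, so $G$ is of type $\F_\infty$.

\emph{Lower bounds.} Let $m=k+1$. The group $G$ contains $F$, and acts on the Cantor set from the right through its image in $V$. Choose $g_1,\dots,g_m\in F$ with disjoint supports such that $g_i$ has slope $2$ at a fixed point $p_i$. They generate a subgroup $\Z^m$. Let $\chi\colon G\to\Z^m$ record the base $2$ logarithms of the slopes at $p_1,\dots,p_m$. By the chain rule, $\chi$ is Lipschitz and $\Z^m$-equivariant, and it is the identity on $\Z^m$.

Assign to an $m$-simplex in $G$ the signed volume of the affine simplex spanned by its image under $\chi$. Pulling back along an equivariant chain map $\iota\colon C_*(Y)\to C_*(G)$, as above, gives a bounded $\Z^m$-invariant cocycle $v$ on $Y$. Extend the inclusion $\Z^m\to G$ to an equivariant cellular map $\R^m\to Y$. The pullback of $v$ represents the volume class of $\Z^m$, so it takes the value $1$ on each unit cube. The boundary of a cube of side $r$ therefore maps to a $k$-sphere of volume at most $Cr^k$, and $v$ takes the value $r^{k+1}$ on every filling of it. Since $v$ is bounded, both functions grow at least like $n^{1+1/k}$.
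\end{proof}

\end{document}
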